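\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[hidelinks]{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem*{theoremA*}{Theorem A}
\newtheorem*{theoremB*}{Theorem B}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Compacts}{\mathfrak{K}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Ind}{\operatorname{Index}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\CAT}{\operatorname{CAT}}

\begin{document}

\title[Baum--Connes with Coefficients in Real Rank One]{The Baum--Connes Conjecture with Coefficients for Rank One Lie Groups and Locally Compact Hyperbolic Groups}
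\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Baum--Connes conjecture with coefficients for every connected Lie group whose simple factors have real rank at most one, including $Sp(n,1)$ and $F_{4(-20)}$. It follows that the conjecture holds for every second countable, locally compact hyperbolic group. The proof joins the trivial representation to a de Rham--Witten cycle through Besov-type completions of the de Rham complex of the symmetric space, on which the group acts with polynomial growth.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a second countable, locally compact group. The \emph{Baum--Connes conjecture with coefficients} for $G$ is the statement that the assembly map
\begin{equation}\label{eq-assembly}
K_*^G(\underline EG;A)\longrightarrow K_*(C^*_r(G,A))
\end{equation}
is bijective for all separable $G$-$C^*$-algebras $A$ \cite{BCH94}. Unlike its special case $A=\C$, this statement passes to closed subgroups, so a proof for a single Lie group settles the matter for all of its discrete subgroups. It is false in general \cite{HLS02}, and counterexamples with $A=\C$ have recently been announced \cite{OAI26}. For connected Lie groups, injectivity is due to Kasparov \cite{Ka88} and the case $A=\C$ to Chabert, Echterhoff and Nest \cite{CEN03}. Surjectivity with coefficients for these groups is a central open problem; see \cite{GJV19,Va26} for surveys.

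There are two main general results.

\begin{theorem*}[Higson--Kasparov \cite{HK01}; Lafforgue \cite{La12}]
The conjecture with coefficients holds for $G$ if $G$ is a-T-menable, or if $G$ acts continuously and properly on a hyperbolic graph of bounded degree.
\end{theorem*}

The first result covers $SO(n,1)$ and $SU(n,1)$, which had been treated earlier in \cite{Ka84,JK95}. Neither covers the remaining simple groups of real rank one, $Sp(n,1)$ for $n\ge2$ and $F_{4(-20)}$. These have Property (T), and being connected and noncompact they cannot act properly on a graph. We shall prove the following.

\begin{theoremA*}
The assembly map \eqref{eq-assembly} is an isomorphism for every separable coefficient algebra if $G$ is
\begin{enumerate}[\rm (i)]
\item a connected Lie group whose Levi factor has only simple factors of real rank at most one;
\item a second countable, locally compact hyperbolic group; or
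\item a closed subgroup of a finite product of such groups and of second countable a-T-menable groups.
\end{enumerate}
\end{theoremA*}

In (ii), \emph{hyperbolic} means compactly generated and Gromov hyperbolic for a word metric. The groups in (i) are exactly the connected Lie groups with the approximation property \cite{HKL16}. Part (iii) includes all discrete subgroups of $Sp(n,1)$ and $F_{4(-20)}$, without any finiteness assumption, so the torsion-free ones among them satisfy the Kadison--Kaplansky conjecture.

The closest earlier work is that of Julg. He announced the case of $Sp(n,1)$ in \cite{Ju02}, with a strategy based on Cowling's uniformly bounded representations and on a BGG complex on the boundary sphere. The strategy was revised in \cite{Ju19}, and an estimate that this program requires was proved by Julg and Nishikawa \cite{JN22}. We know of no complete published proof for $Sp(n,1)$, and of no proof for $F_{4(-20)}$. Our argument is independent of that program and is the same for all rank one groups. It uses neither the principal series nor hypoelliptic analysis.

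Our starting point is the proof of the conjecture for $\CAT(0)$-cubical groups by Brodzki, Guentner, Higson and Nishikawa \cite{BGHN21}. They connect an exactly equivariant cycle of index one, modelled on the work of Pytlik and Szwarc, to a de Rham cycle with a Witten perturbation. Property (T) forbids such a connection through unitary representations. We shall show that it can be made through representations of polynomial growth, using only the de Rham differential and varying the norm.

Let $G$ be a connected simple Lie group of real rank one with trivial center. Let $X=G/K$ be its symmetric space, with base point $x_0$, and write $|g|=d(x_0,gx_0)$; the metric is normalized in Section~\ref{sec-half}. The geodesic compactification $\Xb$ is a smooth $G$-manifold with boundary. Fix a boundary defining function $r$ on $\Xb$, positive on $X$. For $u\in\R$, let $G$ act on differential forms on $X$ by
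\[
\pi_u(g)\omega=r^{-u}\,(g^{-1})^*(r^u\omega).
\]

\begin{theoremB*}
For each sufficiently large integer $m$ there is an increasing family of complexes $(H_t^*,d)$, $t\ge0$, of Hilbert spaces of differential forms on $X$, with bounded differentials and inclusions, and with the following properties.
\begin{enumerate}[\rm (i)]
\item The inclusion of the constants into $H^*_t$ is an isomorphism in cohomology.
\item Each $\pi_u$ is a strongly continuous representation on $H_t^*$, and
\[
\|\pi_u(g)\|\le C_{t,u}\,(1+|g|)^2\,e^{|t-u|\,|g|}.
\]
The operator $\pi_u(g)$ is norm-continuous in $u$, uniformly for $g$ in compact sets.
\item If $t\le t'<t+1$, then $[d,\pi_u(g)]$ is a compact operator from $H^*_{t'}$ into the smaller space $H^*_t$, and is norm-continuous in $g$.
\item For large $t$, multiplication by $r^t$ is an isomorphism from $H_t^k$ onto the Sobolev space of $k$-forms of order $m-k$ on the Riemannian manifold $X$.
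\end{enumerate}
\end{theoremB*}

Thus the pair $(H_t^*,\pi_t)$ is an equivariant resolution of $\C$ when $t=0$, and is a unitary de Rham--Witten complex when $t$ is large. Part (iii) will show that all of these pairs act in the same way on $K_*(C^*_r(G,A))$.

Several of the ideas that we use are borrowed. The passage to non-unitary representations was proposed by Julg. That slowly growing representations act on the $K$-theory of reduced crossed products was observed by Higson and Lafforgue \cite{La10}. The use of $\Xb$ at the end of the proof comes from \cite{JK95}. Our norms are suggested by the atomic description of Besov spaces \cite{FJ85}, and they do the work of the norms on Rips chains in \cite{La12}. The new ingredients are the complexes $H_t^*$ and the comparison result, Theorem~\ref{thm-comparison}.

We prove nothing about simple groups of higher rank. There, strong Property (T) obstructs arguments based on slowly growing representations \cite{La10}.

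Section~\ref{sec-slow} contains the $K$-theory that we need. Section~\ref{sec-half} studies a model for $H_t^*$ on a half-space, and Section~\ref{sec-family} constructs $H_t^*$ and proves Theorem~B. Theorem~A is proved in Section~\ref{sec-proofs}. Until the last proof in the paper, $G$ and $X$ are as in Theorem~B, and $n=\dim X$.

\section{Cycles of Slow Growth}\label{sec-slow}

Fix a separable $G$-$C^*$-algebra $A$. Write $B=C^*_r(G,A)$, let $B^+$ be $B$ with a unit adjoined, and let $u_g$ be the canonical unitary multipliers of $B$.

\begin{definition}
A strongly continuous representation $\pi$ of $G$ on a separable Hilbert space $H$ has \emph{rate $s$} if $\|\pi(g)\|\le Ce^{s|g|}$ for some $C$ and all $g$.
\end{definition}

The adjoints $\pi(g)^*$ are strongly continuous too, because weakly continuous representations are strongly continuous. For $f\in C_c(G,A)$ put
\[
\pi(f)=\int_G\pi(g)\otimes f(g)u_g\,dg .
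\]
This defines an algebra homomorphism into the adjointable operators on $H\otimes B$. If $k$ is a norm-continuous function from $G$ to the compact operators, then
\begin{equation}\label{eq-compact}
k(f):=\int_Gk(g)\otimes f(g)u_g\,dg\ \in\ \Compacts\otimes B.
\end{equation}
So $\pi(f)$ multiplies $\Compacts\otimes B^+$ into $\Compacts\otimes B$ on either side. It therefore extends, with the same norm, to an adjointable operator on $H\otimes B^+$.

\begin{lemma}[Compare \cite{La10}]\label{lem-radius}
There is a constant $\kappa$, depending only on $G$, with the following property. If $\pi$ has rate $s$ and $f$ is supported in $\{|g|\le R\}$, then the spectral radius of $\pi(f)$ is at most $e^{\kappa sR}\|f\|_B$.
\end{lemma}

\begin{proof}
Represent $A$ faithfully on a Hilbert space $V$. The norm of $\pi(f)$ is its norm on $L^2(G,H\otimes V)$, where
\[
(\pi(f)\xi)(x)=\int_G\bigl(\pi(g)\otimes x^{-1}(f(g))\bigr)\xi(g^{-1}x)\,dg .
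\]
This operator has propagation at most $R$ for the pseudometric $|xy^{-1}|=d(x^{-1}x_0,y^{-1}x_0)$.

The space $X$ has Nagata dimension $n$ \cite[Theorem 3.7]{LS05}. So there is a constant $c$, independent of $R$, such that $G$ can be partitioned into Borel sets of diameter at most $cR$, arranged in $n+1$ families, with distinct sets in one family more than $2R$ apart. Let $Y$ be one of the sets, let $z\in Y$, and put $(M\xi)(x)=\pi(xz^{-1})\xi(x)$. Then
\[
\pi(f)1_Y=M(1\otimes f)M^{-1}1_Y,
\]
and the norm of this operator is at most $C^2e^{(2c+1)sR}\|f\|_B$. Within one family these operators have orthogonal supports and orthogonal ranges. Hence
\[
\|\pi(f)\|\le(n+1)C^2e^{(2c+1)sR}\|f\|_B.
\]
Apply this to the powers of $f$, and take $\kappa=2c+1$.
\end{proof}

We shall use a Hilbert module version of the index of a complex modulo compact operators; compare \cite{Se70,Pu82}.

\begin{definition}
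An \emph{essential complex} is a graded, countably generated Hilbert $B^+$-module $E$, nonzero in finitely many degrees, with an adjointable operator $\partial$ of degree one such that $\partial^2$ is compact and $\partial h+h\partial-1$ is compact for some adjointable $h$ of degree $-1$.
\end{definition}

Modulo compact operators $(\partial+h)^2=1+h^2$, and $h$ is nilpotent. So $\partial+h\colon E^{\mathrm{even}}\to E^{\mathrm{odd}}$ has a Fredholm index in $K_0(B^+)$, which we call the index of $(E,\partial)$. It is independent of $h$, since the possible choices form a convex set. It is unchanged by compact perturbations of $\partial$ and by norm-continuous deformations of $(\partial,h)$.

If $\partial^2=0$ and the complex is exact, then the index is zero. Indeed $\partial$ then has closed range, so its kernel and range are complemented \cite[Theorem 3.2]{Lance}, and we can arrange that $\partial h+h\partial=1$.

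\begin{definition}
An \emph{$s$-cycle} is a finite complex $(H^*,d)$ of separable Hilbert spaces and bounded operators, with finite-dimensional cohomology, together with a degree-preserving representation $\pi$ of rate $s$ such that $[d,\pi(g)]$ is compact and norm-continuous in $g$.
\end{definition}

Now fix a class $x\in K_0(B)$. By approximation we may write $x=[p]-[p_0]$, where $p_0\in M_l(\C)$ is a projection and $p\in M_l(B^+)$ is the spectral projection for $(\frac12,\infty)$ of a self-adjoint element
\[
b=p_0+f,\qquad f\in C_c(G,M_l(A)),\qquad\|b^2-b\|\le\tfrac18 .
\]
The element $b^2-b$ lies in $C_c(G,M_l(A))$; say it is supported in $\{|g|\le R\}$. We call $s\in(0,1)$ \emph{admissible} if $e^{\kappa sR}<2$.

Suppose that $s$ is admissible and that $(H^*,d,\pi)$ is an $s$-cycle. Put $E=(H^*\otimes B^+)^l$ and $\pi(b)=p_0+\pi(f)$. By Lemma~\ref{lem-radius}, the spectral radius of $\pi(b)^2-\pi(b)$ is less than $\frac14$. So the spectrum of $\pi(b)$ misses the line $\operatorname{Re}z=\frac12$. Let $P$ be the Riesz idempotent for the part to the right of this line. Its range $PE$ is a complemented submodule, and by \eqref{eq-compact} it commutes with $d$ modulo compact operators.

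Choose a bounded operator $h$ of degree $-1$ on $H^*$ for which $dh+hd-1$ has finite rank. Using $PhP$, we see that $(PE,PdP)$ is an essential complex. Notice that $h$ need not commute with $G$ in any sense. We denote the index by
\[
\Ind_b(H^*,\pi)\in K_0(B^+).
\]
For the trivial representation $\C$, placed in degree zero, it is $[p]$.

\begin{lemma}\label{lem-deformation}
Let $s$ be admissible. Let $(H^*,d,\pi_u)$ be a path of $s$-cycles in which $\pi_u(g)$ is norm-continuous in $u$, uniformly for $g$ in compact sets. Then $\Ind_b(H^*,\pi_u)$ is constant.
\end{lemma}

\begin{proof}
The idempotents $P_u$ are norm-continuous in $u$, so they are conjugate by a norm-continuous family of degree-preserving invertible operators.
\end{proof}

The next result allows us to change the Hilbert spaces.

\begin{theorem}\label{thm-comparison}
Let $s$ be admissible, and let $(H^*,d,\pi)$ and $(H'^*,d',\pi')$ be $s$-cycles. Let $\iota\colon H^*\to H'^*$ be a bounded, injective, equivariant chain map that is an isomorphism in cohomology. Assume that
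\[
[d',\pi'(g)]=\iota\,k(g),
\]
where $k(g)\colon H'^*\to H^*$ is compact and norm-continuous in $g$. Then
\[
\Ind_b(H^*,\pi)=\Ind_b(H'^*,\pi').
\]
\end{theorem}

\begin{proof}
The mapping cone of $\iota$ is an exact complex of Hilbert spaces, so it has a bounded contraction. The same is then true of the cone of $\iota\colon E\to E'$. This last map is injective, since its adjoint has dense range. Hence the algebraic quotient complex $E'/\iota E$ is exact.

We have $P'\iota=\iota P$ and $[d',P']=\iota k_0$, where
\[
k_0=\frac1{2\pi i}\oint(z-\pi(b))^{-1}\,k(f)\,(z-\pi'(b))^{-1}\,dz
\]
is compact. So $P'$ induces a chain map on $E'/\iota E$. Its range $P'E'/\iota PE$ is a direct summand, and is therefore exact.

Write $\partial=PdP$ and $\partial'=P'd'P'$, and let $c=Pk_0d'P'$. Then $c$ is compact, $\partial'\iota=\iota\partial$ and $\partial'^2=\iota c$. Since $\iota$ is injective, it follows that $\partial^2=c\iota$ and $\partial c=c\partial'$. Therefore the operator
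\[
\mathcal D(\xi,\eta)=(-\partial\xi-c\eta,\ \iota\xi+\partial'\eta)
\]
on $PE^{*+1}\oplus P'E'^*$ has square zero.

This complex is exact. Indeed, if $\mathcal D(\xi,\eta)=0$, then $\eta$ is a cocycle in $P'E'/\iota PE$, so $\eta=\iota\xi_1+\partial'\eta_1$ for some $\xi_1,\eta_1$. Then $(\xi,\eta)-\mathcal D(\xi_1,\eta_1)$ is a cocycle of the form $(\xi_2,0)$, and $\iota\xi_2=0$ forces $\xi_2=0$. So the index of $\mathcal D$ is zero.

On the other hand, we may drop the compact operator $c$ and then replace $\iota$ by $\lambda\iota$, for $0\le\lambda\le1$. If $h$ and $h'$ are contractions modulo compact operators for $\partial$ and $\partial'$, then
\[
(\xi,\eta)\longmapsto(-h\xi,\ \lambda h'\iota h\xi+h'\eta)
\]
is one for the deformed operator. Setting $\lambda=0$, we find that the index of $\mathcal D$ is $\Ind_b(H'^*,\pi')-\Ind_b(H^*,\pi)$.
\end{proof}

\section{Differential Forms on a Half-Space}\label{sec-half}

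Fix an Iwasawa decomposition of $G$, with nilpotent factor $N$. The Lie algebra of $N$ is a sum of root spaces $\mathfrak n=\mathfrak n_1\oplus\mathfrak n_2$, where $\mathfrak n_2$ may be zero. Parametrize the abelian factor as $\{a_\tau:\tau>0\}$, so that $a_\tau$ acts on $\mathfrak n_i$ by $\tau^i$. Normalize the metric so that $|a_\tau|=|\log\tau|$.

We use the smooth structure on $\Xb$ constructed by Oshima \cite{Os78}. In this structure $\Xb$ is a compact manifold with boundary, $G$ acts smoothly, and the map $(\nu,\tau)\mapsto\nu a_\tau x_0$ extends to a diffeomorphism
\[
U:=N\times[0,\infty)\ \xrightarrow{\ \cong\ }\ \Xb\setminus\{\infty\},
\]
where $\infty$ is the boundary point fixed by $N$. In these coordinates $N$ acts by left translation, and
\[
a_\lambda(\nu,\tau)=(a_\lambda\nu a_\lambda^{-1},\lambda\tau).
\]
So $a_\lambda$ acts as an automorphism of the Lie group $N\times\R$. The stabilizer of $o=(1,0)$ is the parabolic subgroup $P_o$ opposite to $N$. There is an element $w\in K$ that exchanges $o$ with $\infty$ and conjugates $a_\tau$ to $a_\tau^{-1}$. Functions in $C_c^\infty(U)$ are not required to vanish at $\tau=0$.

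Put
\[
q=\tfrac12(1+\dim\mathfrak n_1+2\dim\mathfrak n_2),
\]
and fix an integer $m\ge q+2n+1$. Choose a left-invariant frame on $N\times\R$ consisting of $\partial_\tau$ and bases of $\mathfrak n_1$ and $\mathfrak n_2$. Coefficients and derivatives of forms on $U$ will be taken in this frame.

\begin{definition}
Let $W^k$ be the Hilbert space of $k$-forms on $U$ whose derivatives of order at most $m-k$ are square-integrable for Haar measure. Write $\|\alpha\|$ for its norm, and $|\alpha|_{\mathrm{top}}$ for the $L^2$-norm of the derivatives of order exactly $m-k$. A form has \emph{height at most $R$} if it vanishes where $\tau>R$. Let $S$ be the operator of pullback by $a_e$, so that $S^j=a_{e^j}^*$.
\end{definition}

The operators $d\colon W^k\to W^{k+1}$ and $S^{\pm1}\colon W^k\to W^k$ are bounded, and $S$ divides heights by $e$.

\begin{lemma}\label{lem-scaling}
Let $\alpha\in W^k$, $i\ge0$ and $\phi\in C_c^\infty(U)$. Then:
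\begin{enumerate}[\rm (i)]
\item $\|S^{-i}\alpha\|\le e^{qi}\|\alpha\|$ and $|S^{-i}\alpha|_{\mathrm{top}}\le e^{-i}\|\alpha\|$.
\item $\|\phi\,S^{-i}\alpha\|\le C_\phi\|\alpha\|$.
\item If $\alpha$ has height at most $1$, then $\|\alpha\|\le C|\alpha|_{\mathrm{top}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A derivative of order $l$ of a coefficient of $S^{-i}\alpha$ is the corresponding derivative for $\alpha$, composed with $a_{e^{-i}}$ and multiplied by a factor of at most $e^{-li}$. Composition with $a_{e^{-i}}$ multiplies $L^2$-norms by $e^{qi}$. This gives (i), since $m-k\ge q+1$.

It also shows that the derivatives of $S^{-i}\alpha$ of order at least $q$ have $L^2$-norm at most $\|\alpha\|$. Those of lower order are bounded pointwise by $C\|\alpha\|$, by the Sobolev embedding theorem. This gives (ii).

For (iii), use repeatedly the inequality $\|v\|_{L^2}\le\|\partial_\tau v\|_{L^2}$, which holds for functions of height at most $1$.
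\end{proof}

\begin{lemma}\label{lem-poincare}
If $\alpha\in W^k$ is closed and has height at most $R$, then $\alpha=d\eta$ for some $\eta\in W^{k-1}$ of height at most $R+1$, with $\|\eta\|\le C_R\|\alpha\|$.
\end{lemma}

\begin{proof}
If $k=0$ then $\alpha=0$, so let $k\ge1$. Put $\varrho_i(\nu,\tau)=(\nu,-i\tau)$, and choose $c_1,\dots,c_{m+2}$ with $\sum_i c_i(-i)^l=1$ for $0\le l\le m+1$. Extend $\alpha$ to $\tau<0$ as $\sum_i c_i\varrho_i^*\alpha$. The extension $\tilde\alpha$ is closed, and its Sobolev norm of order $m-k$ on $N\times\R$ is at most $C\|\alpha\|$.

Let $\Delta$ be the Hodge Laplacian of a left-invariant metric on $N\times\R$, and let $\zeta=(1+\Delta)^{-1}\tilde\alpha$. Then $\zeta$ is closed, and $\tilde\alpha=\zeta+dd^*\zeta$. By elliptic regularity in bounded geometry \cite{Sh92}, $\zeta$ has $m-k+2$ derivatives in $L^2$.

Let $\chi(\tau)$ be a smooth function equal to $1$ for $\tau\le R$ and to $0$ for $\tau\ge R+1$. On $U$, the form
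\[
\alpha'=\alpha-d(\chi\,d^*\zeta)=\chi\zeta-d\chi\wedge d^*\zeta
\]
is closed, has height at most $R+1$, and has $m-k+1$ derivatives in $L^2$. So we may take
\[
\eta=\chi\,d^*\zeta-\int_\tau^\infty\iota_{\partial_\tau}\alpha' ,
\]
where $\iota_{\partial_\tau}$ denotes contraction and the integral is along the vertical lines.
\end{proof}

Here is the main definition of this section.

\begin{definition}\label{def-local}
For $t\ge0$, let $L_t^k$ be the space of $k$-forms on $X$ that can be written
\begin{equation}\label{eq-layers}
\omega=\sum_{j\ge0}S^j\alpha_j,\qquad\sum_{j\ge0}e^{-2tj}\|\alpha_j\|^2<\infty,
\end{equation}
where $\alpha_j\in W^k$, and $\alpha_j$ has height at most $1$ for $j\ge1$. We call the $\alpha_j$ \emph{layers} of $\omega$. The square of the norm of $\omega$ is the infimum of the second sum over all choices of layers.
\end{definition}

The first sum in \eqref{eq-layers} is locally finite on $X$. So $L_t^k$ is the quotient of a Hilbert space by a closed subspace. The operator $d\colon L_t^k\to L_t^{k+1}$ is bounded.

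\begin{remark}\label{rem-height}
If we allow layers of height at most $R$, we obtain the same space with an equivalent norm. To see this, fix a positive integer $c\ge\log R$. Write $S^j\alpha_j=S^{j-c}(S^c\alpha_j)$ for $j>c$, and absorb the remaining terms into the zeroth layer.
\end{remark}

\begin{lemma}\label{lem-multipliers}
Multiplication by $\phi\in C_c^\infty(U)$ is bounded on $L_t^k$, with norm at most $C\|\phi\|_{C^m}$. If $\beta$ is a smooth, compactly supported $1$-form on $U$ and $t\le t'<t+1$, then exterior multiplication by $\beta$ is a compact operator from $L_{t'}^k$ to $L_t^{k+1}$.
\end{lemma}

\begin{proof}
On the $j$th layer these operators multiply by $S^{-j}\phi$ and $S^{-j}\beta$. We have
\[
\|S^{-j}\phi\|_{C^m}\le\|\phi\|_{C^m}
\quad\text{and}\quad
\|S^{-j}\beta\|_{C^m}\le e^{-j}\|\beta\|_{C^m}.
\]
The first assertion follows. By the Rellich lemma, multiplication by $S^{-j}\beta$ is compact from $W^k$ to $W^{k+1}$. So on the weighted spaces of sequences of layers, $\beta$ acts as a direct sum of compact operators whose norms are $O(e^{(t'-t-1)j})$. Such a sum is compact.
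\end{proof}

\begin{theorem}\label{thm-local-exact}
Every closed form of finite height in $L_t^k$ is the differential of a form of finite height in $L_t^{k-1}$.
\end{theorem}

\begin{proof}
Write $\omega$ as in \eqref{eq-layers}. We shall first modify the layers so that each is closed. Since $d\omega=0$, the form
\[
\sigma_j=\sum_{i\le j}S^{i-j}d\alpha_i=-\sum_{i>j}S^{i-j}d\alpha_i
\]
has the two descriptions shown. By the first it is a closed element of $W^{k+1}$, and by the second it has height at most $1$. So parts (iii) and (i) of Lemma~\ref{lem-scaling} give
\[
\|\sigma_j\|\le C|\sigma_j|_{\mathrm{top}}\le C'\sum_{i\le j}e^{i-j}\|\alpha_i\|.
\]
Since $t\ge0$, Young's inequality shows that $\sum_j e^{-2tj}\|\sigma_j\|^2<\infty$.

By Lemma~\ref{lem-poincare}, $\sigma_j=d\beta_j$, where $\beta_j\in W^k$ has height at most $2$ and $\|\beta_j\|\le C\|\sigma_j\|$. Put $\beta_{-1}=0$ and
\[
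\alpha_j'=\alpha_j-\beta_j+S^{-1}\beta_{j-1}.
\]
These forms are closed, because $\sigma_j-S^{-1}\sigma_{j-1}=d\alpha_j$. They have height at most $2e$ for $j\ge1$, and $\alpha_0'$ has finite height. The forms $S^j\beta_j$ eventually vanish on each compact subset of $X$, so by telescoping $\omega=\sum_j S^j\alpha_j'$. Now apply Lemma~\ref{lem-poincare} to each $\alpha_j'$, and use Remark~\ref{rem-height}.
\end{proof}

The last result of this section says that, locally, $L_t^k$ does not depend on the choice of Iwasawa coordinates.

\begin{lemma}\label{lem-charts}
Let $\phi,\psi\in C_c^\infty(U)$. The operators $T_g\colon\omega\mapsto\psi\,g^*(\phi\omega)$ are bounded on $L_t^k$, uniformly for $g$ in compact subsets of $G$.
\end{lemma}

\begin{proof}
Restrict $g$ to a compact set. The operators $T_g$ are uniformly bounded on $W^k$, so we need only consider layers of large index $j$. If $g_j=a_{e^j}\,g\,a_{e^{-j}}$, then
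\[
T_gS^j\alpha=S^j\alpha',\qquad\text{where}\quad\alpha'=S^{-j}(\psi\,g^*\phi)\cdot g_j^*\alpha .
\]
By Remark~\ref{rem-height} it suffices to show that, when $\alpha$ has height at most $1$, the form $\alpha'$ has bounded height and $\|\alpha'\|\le C\|\alpha\|$. The first factor in $\alpha'$ is uniformly bounded in $C^m$.

Let $y=(\nu,\tau)\in\supp\alpha'$, and put $z=a_{e^{-j}}y$. Then $z\in\supp\psi$ and $gz\in\supp\phi$. So the $\tau$-coordinates of $z$ and $gz$ are comparable, and hence so are those of $y$ and $g_jy$. Thus $\tau\le R$ for a constant $R$.

Put $\xi=a_{e^{-j}}\nu a_{e^j}$, so that $z=(\xi,e^{-j}\tau)$. For large $j$ we have $g(\xi,0)=(\xi',0)$, where $\xi$ and $\xi'$ lie in a fixed compact subset of $N$. Then $v=\xi'^{-1}g\xi$ lies in a fixed compact subset of $P_o$, and
\[
g_j\nu=\nu'v_j,\qquad\text{where }\nu'\in N\text{ and }v_j=a_{e^j}\,v\,a_{e^{-j}} .
\]
Conjugation by $a_e$ fixes a Levi factor of $P_o$ and contracts its unipotent radical. So all the $v_j$ lie in one compact subset of $P_o$.

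The elements of $P_o$ map the segment $\{1\}\times[0,R]$ into $U$. By compactness, along this segment the $v_j$ have uniformly bounded derivatives of order at most $m+1$, and Jacobians bounded away from zero. Left translations preserve our frame, so the same bounds hold for $g_j$ at $y$. The chain rule and a change of variables now give $\|\alpha'\|\le C\|\alpha\|$.
\end{proof}

\section{A Family of De Rham Complexes}\label{sec-family}

In this section we shall prove Theorem~B. Put $U'=wU=\Xb\setminus\{o\}$. Fix $\phi_0\in C_c^\infty(U)$ equal to $1$ near $o$, and put $\phi_1=w^*(1-\phi_0)\in C_c^\infty(U)$.

\begin{definition}
For $t\ge0$, let $H_t^k$ be the Hilbert space of $k$-forms $\omega$ on $X$ for which $\phi_0\omega$ and $\phi_1w^*\omega$ lie in $L_t^k$, with
\[
\|\omega\|_{H_t}^2=\|\phi_0\omega\|_{L_t}^2+\|\phi_1w^*\omega\|_{L_t}^2 .
\]
\end{definition}

Since $\omega=\phi_0\omega+(w^{-1})^*(\phi_1w^*\omega)$, Lemma~\ref{lem-charts} shows that
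\[
\|\psi\,g^*\omega\|_{L_t}\le C\|\omega\|_{H_t}
\]
for each $\psi\in C_c^\infty(U)$, uniformly for $g$ in compact sets. So the natural action $\pi_0$ on $H_t^k$ is locally bounded. Moreover the norms of $H_t^k$ and $L_t^k$ are equivalent on forms supported in a given compact subset of $U$.

By Lemma~\ref{lem-multipliers}, the operator $d$ is bounded on $H_t^*$, and smooth functions on $\Xb$ act boundedly, with norm controlled by their $C^m$-norm. By the same lemma, smooth $1$-forms on $\Xb$ act compactly from $H_{t'}^*$ to $H_t^*$ when $t\le t'<t+1$, again with norm controlled by their $C^m$-norm. Finite sums of layers lie in $W^k$, so the smooth forms on $\Xb$ are dense in $H_t^*$. It follows that $\pi_0$ is strongly continuous.

The function $c_g=((g^{-1})^*r)/r$ is smooth and positive on $\Xb$, and depends smoothly on $g$. We have
\[
\pi_u(g)=c_g^{\,u}\,\pi_0(g)
\qquad\text{and}\qquad
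[d,\pi_u(g)]=u\,d\log c_g\wedge\pi_u(g).
\]
These formulas give part (iii) of Theorem~B and the continuity assertions in part (ii). The three theorems that follow supply the rest.

\begin{theorem}\label{thm-growth}
On $H_t^k$ we have $\|\pi_u(g)\|\le C_{t,u}(1+|g|)^2e^{|t-u|\,|g|}$.
\end{theorem}

\begin{proof}
Put $\Sigma=\pi_u(a_e^{-1})=r^{-u}Sr^u$. By the Cartan decomposition it suffices to estimate $\Sigma^l$ for integers $l\ge0$. On $U$ we have $r=\tau v$, where $v$ is smooth and positive. Hence for $i\ge0$,
\[
\Sigma^{-i}\omega=e^{-ui}\,v_i\,S^{-i}\omega
\quad\text{and}\quad
\Sigma^i\omega=e^{ui}\,S^i(v_i^{-1}\omega),
\]
where $v_i=((S^{-i}v)/v)^u$. On each compact subset of $U$ the functions $v_i^{\pm1}$ are bounded in $C^m$, uniformly in $i$.

We claim that for $\psi\in C_c^\infty(U)$ and $i\ge0$,
\begin{equation}\label{eq-two-bounds}
\|\Sigma^i\psi\|\le Ce^{(u-t)i}
\qquad\text{and}\qquad
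\|\psi\,\Sigma^{-i}\|\le C(1+i)e^{(t-u)i}.
\end{equation}
The sets $a_{e^{-i}}(\supp\psi)$ all lie in one compact subset of $U$, so in both cases we may work in $L_t^k$.

For the first bound, the layers of $v_i^{-1}\psi\omega$, including the zeroth, may be taken to have bounded height. The operator $S^i$ raises the index of each layer by $i$, and this gains the factor $e^{-ti}$.

For the second bound, write $\omega$ as in \eqref{eq-layers}, with $\sum_j e^{-2tj}\|\alpha_j\|^2\le1$. The sum $\sum_{j>i}S^{j-i}\alpha_j$ has norm at most $e^{ti}$ in $L_t^k$. The remaining terms go into the zeroth layer, and Lemma~\ref{lem-scaling}(ii) gives
\[
\sum_{j\le i}\|\psi\,S^{j-i}\alpha_j\|\le C\sum_{j\le i}\|\alpha_j\|\le C(1+i)e^{ti}.
\]
This proves \eqref{eq-two-bounds}.

Conjugating the second bound by $\pi_u(w)$, we obtain
\begin{equation}\label{eq-third-bound}
\|\psi'\,\Sigma^{i}\|\le C(1+i)e^{(t-u)i}\qquad\text{for }\psi'\in C_c^\infty(U').
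\end{equation}
Now the function $\theta=\phi_0-S\phi_0$ lies in $C_c^\infty(U\cap U')$, and
\[
1=(1-\phi_0)+\sum_{i=0}^{l-1}S^i\theta+S^l\phi_0 .
\]
Multiplying by $\Sigma^l$, we find that
\[
\Sigma^l=(1-\phi_0)\Sigma^l+\sum_{i=0}^{l-1}\Sigma^i\,\theta\,\Sigma^{l-i}+\Sigma^l\phi_0 .
\]
In the middle terms write $\theta=\psi\theta$, with $\psi\in C_c^\infty(U)$. By \eqref{eq-two-bounds} and \eqref{eq-third-bound}, each of the $l+2$ terms has norm at most $C(1+l)e^{|t-u|l}$.
\end{proof}

Let $\mathcal W^k$ be the Sobolev space of $k$-forms of order $m-k$ for the $G$-invariant metric on $X$. If we multiply the vector fields in our frame by $\tau$, or by $\tau^2$ for those in $\mathfrak n_2$, we obtain a frame on $X$ that is invariant under $N$ and the $a_\lambda$. Computing in it, and in its translate by $w$, we obtain three facts:
\begin{enumerate}[\rm (a)]
\item The covariant derivatives of positive order of a function in $C^\infty(\Xb)$ vanish at infinity.
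\item The covariant derivatives of positive order of $\log r$ are bounded.
\item The function $\log r+d(x_0,\cdot)$ is bounded.
\end{enumerate}

\begin{theorem}\label{thm-large-t}
If $t>q$, then multiplication by $r^t$ is an isomorphism from $H_t^k$ onto $\mathcal W^k$.
\end{theorem}

\begin{proof}
Both $H_t^k$ and $r^{-t}\mathcal W^k$ are preserved by $w$ and by $C^\infty(\Xb)$. So we may consider only forms supported in a fixed compact subset of $U$, and we may replace $r$ by $\tau$.

Choose $\chi\in C_c^\infty(0,\infty)$ with $\sum_{l\in\Z}\chi(e^l\tau)=1$. The norms of $W^k$ and $\mathcal W^k$ are equivalent on forms supported in $N\times\supp\chi$, and $S$ is an isometry of $\mathcal W^k$. Therefore $\|\tau^t\omega\|^2_{\mathcal W}$ is comparable to
\begin{equation}\label{eq-bands}
\sum_{l\ge-c}e^{-2tl}\,\|\chi\,S^{-l}\omega\|^2 ,
\end{equation}
for a sufficiently large constant $c$.

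Since $\omega=\sum_lS^l(\chi S^{-l}\omega)$, the sum \eqref{eq-bands} dominates $\|\omega\|_{L_t}^2$ up to a constant. Conversely, if $\omega$ is written as in \eqref{eq-layers}, then Lemma~\ref{lem-scaling}(i) gives
\[
e^{-tl}\|\chi\,S^{-l}\omega\|\le C\sum_{j\le l+c}e^{(q-t)(l-j)}\,e^{-tj}\|\alpha_j\|.
\]
As $t>q$, Young's inequality completes the proof.
\end{proof}

\begin{theorem}\label{thm-cohomology}
For every $t\ge0$, the cohomology of $H_t^*$ consists of the constant functions, in degree zero.
\end{theorem}

\begin{proof}
We first show that $H_{t'}^*/H_t^*$ is exact when $t\le t'<t+1$. Smooth $1$-forms on $\Xb$ map $H_{t'}^*$ into $H_t^*$, so on the quotient $d$ commutes with $C^\infty(\Xb)$. Using $\phi_0$ and $w$, it therefore suffices to treat a form $\omega\in L_{t'}^k$ with compact support in $U$ and with $d\omega\in L_t^{k+1}$.

By Theorem~\ref{thm-local-exact}, $d\omega=d\omega_1$ for some $\omega_1\in L_t^k$ of finite height. By the same theorem, $\omega-\omega_1=d\eta$ for some $\eta\in L_{t'}^{k-1}$. If $\psi\in C_c^\infty(U)$ equals $1$ on the support of $\omega$, then
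\[
\omega-d(\psi\eta)=\psi\omega_1-d\psi\wedge\eta\ \in\ H_t^k,
\]
as required.

It follows that $H_t^*$ has the same cohomology as the union of all the $H_{t'}^*$. By Theorem~\ref{thm-large-t} this union is $\bigcup_{t'}r^{-t'}\mathcal W^*$. Its cohomology in degree zero is $\C$. So let $\omega\in r^{-t'}\mathcal W^k$ be closed, with $k\ge1$.

Let $\Delta$ be the Hodge Laplacian of $X$. By (b), $r^{t'}\Delta r^{-t'}-\Delta$ is a first-order operator whose coefficients are bounded, together with all their derivatives. Hence for large $c$ the operator $c+\Delta$ is invertible on the weighted Sobolev spaces, and its inverse gains two derivatives. The form $\zeta=(c+\Delta)^{-1}\omega$ is closed, and $\omega=c\zeta+dd^*\zeta$. After repeating this step finitely many times, we may assume by the Sobolev embedding theorem that $\omega$ is of class $C^m$, and that its covariant derivatives of order at most $m$ grow at most exponentially.

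Identify $X$ with the convex set $\mathfrak n\times(0,\infty)$, using the exponential map of $N$. Exponential growth in $d(x_0,\cdot)$ is the same thing as polynomial growth in the convex function
\[
\ell(Y,\tau)=|Y|+\tau+\tau^{-1}.
\]
The invariant frame and the coordinate frame are related, in both directions, by matrices of polynomials in $Y$, $\tau$ and $\tau^{-1}$. So the coordinate derivatives of $\omega$ of order at most $m$ grow polynomially in $\ell$. By convexity of $\ell$, the same is true of the primitive of $\omega$ given by the straight-line homotopy to $x_0$. Since $X$ has exponential volume growth, this primitive lies in $r^{-t''}\mathcal W^{k-1}$ for large $t''$.
\end{proof}

The proof of Theorem~B is complete.

\section{Proofs of the Main Results}\label{sec-proofs}

Fix $T>q$. Let $D=d+d^*$, acting on the Hilbert space $\mathcal H$ of $L^2$-forms on $X$, and let $\Lambda=(1+D^2)^{1/2}$. By Theorem~\ref{thm-large-t}, the maps $\omega\mapsto\Lambda^{m-k}(r^T\omega)$ identify $H_T^*$ with $\mathcal H$. They carry $\pi_T$ to the natural unitary representation, and they carry $d$ to the bounded operator given on $k$-forms by
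\[
\delta=\Lambda^{m-k-1}\,(d-T\,d\log r\wedge)\,\Lambda^{k-m}.
\]
The complex $(\mathcal H,\delta)$ has finite-dimensional cohomology, so $L=\delta+\delta^*$ is a self-adjoint Fredholm operator. Put $F=\operatorname{sign}(L)$.

\begin{lemma}\label{lem-kasparov}
With $C(\Xb)$ acting by multiplication, $(\mathcal H,F)$ is a Kasparov cycle for $KK_G(C(\Xb),\C)$.
\end{lemma}

\begin{proof}
The operator $1-F^2$ has finite rank, and $F$ is a continuous function of $L$. By Theorem~B(iii), $g(L)-L$ is compact and norm-continuous in $g$, so the same is true of $g(F)-F$. It remains to show that $[\delta,\phi]$ is compact for $\phi\in C^\infty(\Xb)$.

The commutator $[d,\phi]=d\phi\,\wedge$ is compact on $H_T^*$. So it suffices to show that $\Lambda^a\phi\Lambda^{-a}-\phi$ is compact for each integer $a\ge1$.

Put $V=(D+i)^a$. By fact (a) in Section~\ref{sec-family}, $[V,\phi]$ is a differential operator of order less than $a$ whose coefficients vanish at infinity. So $V\phi V^{-1}-\phi$ is compact. Next, $\Lambda^aV^{-1}=\varphi(D)$, where $\varphi$ is a continuous function of modulus one on $[-\infty,\infty]$. Every continuous function on $[-\infty,\infty]$, applied to $D$, commutes with $\phi$ modulo compact operators. For the resolvents this follows from the compactness of $[D,\phi](D\pm i)^{-1}$, and for $D\Lambda^{-1}$ it then follows from the integral formula of Baaj and Julg \cite{BJ83}. The lemma is proved.
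\end{proof}

Let $\tilde y\in KK_G(C(\Xb),\C)$ be the class of this cycle, and let $y\in KK_G(\C,\C)$ be its restriction to the constant functions.

\begin{theorem}\label{thm-identity}
For every separable $G$-$C^*$-algebra $A$, the class $y$ acts as the identity on $K_*(C^*_r(G,A))$.
\end{theorem}

\begin{proof}
After suspending $A$, it suffices to treat $K_0$. Write $x\in K_0(B)$ as $[p]-[p_0]$, with $b$ as in Section~\ref{sec-slow}, and choose an admissible $s$. By Theorem~B, $(H_t^*,d,\pi_u)$ is an $s$-cycle whenever $|t-u|<s$.

Theorem~\ref{thm-comparison} applies to the inclusion of $\C$ into $(H_0^*,\pi_0)$, with $k(g)=0$. It gives $\Ind_b(H_0^*,\pi_0)=[p]$. If $t\le t'<t+s$, then
\[
\Ind_b(H_t^*,\pi_t)=\Ind_b(H_{t'}^*,\pi_t)=\Ind_b(H_{t'}^*,\pi_{t'}).
\]
The first equality is Theorem~\ref{thm-comparison}, whose hypotheses hold by parts (i) and (iii) of Theorem~B. The second is Lemma~\ref{lem-deformation}. After finitely many steps we reach $\Ind_b(H_T^*,\pi_T)=[p]$.

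Now compute this index on $\mathcal H$, where the representation is unitary and $P$ is the image of $p$ under the associated $*$-homomorphism. Define the powers of $|L|$ to be zero on $\ker L$, and consider the operators
\[
\delta\,|L|^{-\lambda}+\delta^*|L|^{\lambda-2},\qquad0\le\lambda\le1 .
\]
Modulo compact operators they have square $1$ and commute with $P$. At $\lambda=0$ the operator has the form $\delta+h$ used to define the index, and at $\lambda=1$ it is $F$. So $\Ind_b(H_T^*,\pi_T)$ is the Kasparov product of $[p]$ with the class of $(\mathcal H\otimes B^+,F\otimes1)$ in $KK(B^+,B^+)$.

Thus this class fixes $[p]$. It also fixes $[p_0]$, since $F$ has index one. Finally, $B$ maps $\mathcal H\otimes B^+$ into $\mathcal H\otimes B$, so on $K_0(B)$ the class acts as $(\mathcal H\otimes B,F\otimes1)$, which is the reduced descent of $y\otimes1_A$. Hence $y$ fixes $x$.
\end{proof}

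We shall use the following permanence properties of the assembly map, for second countable, locally compact groups \cite{CE01,CEO04}.
\begin{enumerate}[\rm (P1)]
\item If $G'$ is a closed subgroup of $G$, then assembly is bijective for $(G,\operatorname{Ind}_{G'}^GA)$ if and only if it is bijective for $(G',A)$. In particular, the conjecture with coefficients passes to closed subgroups.
\item If $G$ is exact, and assembly is bijective for an invariant ideal of $A$ and for the quotient, then it is bijective for $A$.
\item If a quotient group of $G$ satisfies the conjecture with coefficients, and so do the preimages in $G$ of its compact subgroups, then so does $G$. In particular, the conjecture with coefficients passes to finite products.
\end{enumerate}

\begin{theorem}\label{thm-rank-one}
Every connected simple Lie group of real rank one with trivial center satisfies the Baum--Connes conjecture with coefficients.
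\end{theorem}

\begin{proof}
Injectivity is Kasparov's theorem \cite{Ka88}. The algebra $C(\Xb)\otimes A$ has the ideal $C_0(G/K)\otimes A$, with quotient $C(G/P_o)\otimes A$. These are induced from the amenable groups $K$ and $P_o$, and connected groups are exact \cite{KW99}. By the Higson--Kasparov theorem, (P1) and (P2), assembly is bijective for $C(\Xb)\otimes A$.

Theorem~\ref{thm-identity} shows that $\tilde y$ induces a surjection
\[
K_*\bigl(C^*_r(G,C(\Xb)\otimes A)\bigr)\longrightarrow K_*(C^*_r(G,A)).
\]
The assembly map is natural for equivariant $KK$-morphisms, so it is surjective for $A$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
A group as in (i) has a closed amenable normal subgroup whose quotient is a finite product of groups as in Theorem~\ref{thm-rank-one}. The preimages of compact subgroups of the quotient are amenable. So (i) follows from (P3) and the Higson--Kasparov theorem.

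Let $G$ be a second countable, locally compact hyperbolic group. If $G$ is amenable, the Higson--Kasparov theorem applies. Otherwise $G$ has a compact normal subgroup whose quotient is either totally disconnected, or an open subgroup of the isometry group of a rank one symmetric space of noncompact type \cite[Proposition 5.10]{CCMT15}. By (P3) we may replace $G$ by this quotient.

In the totally disconnected case, $G$ acts properly on a Cayley--Abels graph. This graph is hyperbolic and has bounded degree, so Lafforgue's theorem applies. The isometry groups of real and complex hyperbolic spaces are a-T-menable. Those of the remaining rank one spaces, namely the quaternionic hyperbolic spaces of quaternionic dimension at least two and the Cayley plane, are connected, and are covered by Theorem~\ref{thm-rank-one}. This proves (ii).

Part (iii) follows from (i), (ii), the Higson--Kasparov theorem, (P3) and (P1).
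\end{proof}

\end{document}
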